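\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tX}{\tilde X}
\newcommand{\tM}{\tilde M}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Stability of Aspherical Manifolds under Lower Curvature Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M_i^n,g_i)\xrightarrow{GH}(X^k,\dist_X)$ be closed aspherical manifolds with ${\rm Sec}_{g_i}\ge-1$ and $\diam(M_i)\le D$. We prove that $X$ is the quotient of a contractible topological $k$-manifold by a discrete group of isometries. This extends the stability of tori due to Bru\`e, Naber and Semola to all aspherical manifolds, and confirms conjectures of Rong. When $k\le3$ we reach the same conclusion, for every $n$, assuming only ${\rm Ric}_{g_i}\ge-(n-1)$. In particular, such limits of tori are tori. By examples of Zhou, the range $k\le 3$ is optimal.
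\end{abstract}

\maketitle

\section{Introduction}

How much topology survives a collapse depends both on the curvature bound and on the manifolds that collapse. We consider convergent sequences $(M_i^n,g_i)\xrightarrow{GH}(X^k,\dist_X)$ of closed aspherical manifolds, first under the assumptions
\begin{equation}\label{sec}
{\rm Sec}_{g_i}\ge-1\,,\qquad \diam(M_i)\le D\,.
\end{equation}

If the curvature is also bounded from above, Fukaya \cite{Fukaya} showed that $X$ is the quotient of a contractible manifold by a discrete group. Under \eqref{sec} alone, Bru\`e, Naber and Semola \cite{BNS} proved that limits of tori are tori, and Rong \cite{Rong} proved that limits of nilmanifolds are nilmanifolds. Rong conjectured that, for arbitrary aspherical manifolds, the universal covers have a contractible limit. Our main result proves this and describes $X$, with no assumption on the fundamental groups.

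\begin{theorem}\label{thm:sec}
Let $(M_i^n,g_i)\xrightarrow{GH}(X^k,\dist_X)$ be closed aspherical manifolds satisfying \eqref{sec}. Then $X=Y/\Lambda$, where $Y$ is an Alexandrov space which is a contractible topological $k$-manifold, and $\Lambda$ is a discrete group of isometries of $Y$. Moreover, along a subsequence:
\begin{itemize}
\item[(i)] the universal covers converge to a space $\tX$ homeomorphic to $Y\times\R^{n-k}$;
\item[(ii)] there are exact sequences $1\to K_i\to\pi_1(M_i)\to\Lambda\to1$, with $K_i$ finitely generated and virtually nilpotent of rank $n-k$;
\item[(iii)] $\Lambda$ has no nontrivial finite normal subgroup.
\end{itemize}
\end{theorem}

Here rank means Hirsch length. The group $\Lambda$ can have torsion, since flat Klein bottles collapse to an interval. We do not claim that its finite subgroups act locally linearly.

\bigskip

We next weaken \eqref{sec} to
\begin{equation}\label{ric}
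{\rm Ric}_{g_i}\ge-(n-1)\,,\qquad \diam(M_i)\le D\,,
\end{equation}
and let $k$ be the rectifiable dimension of $X$. It was asked in \cite{BNS} whether limits of tori are still tori, and this was proved there for $n=3$; see \cite[Theorem C]{Rong} for other aspherical $3$-manifolds. Zhou \cite{Zhou} then constructed, for all $n\ge k\ge4$, limits of tori which are not manifolds. We settle all the remaining pairs $(n,k)$.

\begin{theorem}\label{thm:ric}
Let $(M_i^n,g_i)\xrightarrow{GH}(X^k,\dist_X)$ be closed aspherical manifolds satisfying \eqref{ric}. Then $X=Y/\Lambda$, where $Y$ is a simply connected geodesic space of topological dimension $k$, $\Lambda$ is a discrete group of isometries, and {\rm(i)--(iii)} hold along a subsequence. Furthermore:
\begin{itemize}
\item[(a)] if $\tX$ is a topological manifold, then $Y$ and $\tX$ are contractible;
\item[(b)] if $k\le3$, then $Y$ is a contractible topological manifold.
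\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:tori}
Assume \eqref{ric}, and that the $M_i$ are homeomorphic to $T^n$. Then $\pi_1(X)\cong\Z^k$, and $X$ is homeomorphic to $T^k$ if and only if it is a topological manifold. This is always the case when $k\le3$. The same holds for nilmanifolds, with $\pi_1(X)$ torsion-free nilpotent of rank $k$ and $T^k$ replaced by a nilmanifold.
\end{corollary}

Following \cite{Rong}, a group has type $\mathcal A_s$ if, in each quotient by a virtually nilpotent normal subgroup, every finite subgroup has a normalizer of finite index.

\begin{corollary}\label{cor:rong}
Let the $M_i$ be closed and aspherical, with fundamental groups of type $\mathcal A_s$. Assume \eqref{sec}, or assume \eqref{ric} and $k\le3$. Then $X$ is a closed aspherical topological manifold.
\end{corollary}

Theorem \ref{thm:sec} and Corollary \ref{cor:rong} prove Conjectures 0.13 and 0.7 of \cite{Rong} for sectional curvature. Those conjectures have a second form, under a local rewinding Reifenberg condition. In that setting $\tX$ is known to be a manifold, so they follow from Theorem \ref{thm:ric}(a) and \cite[Proposition 0.14]{Rong}. Wang \cite{Wang26} has recently constructed singular fibrations under the Reifenberg condition, which is the route that Rong proposed.

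\bigskip

Let us comment on the proofs. As in \cite{Fukaya,BNS,Rong}, we study the equivariant limit of the universal covers. The argument of \cite{BNS} uses noncollapsed finite covers of bounded diameter. These exist for tori, but not for general nilmanifolds; see \cite{Zamora}, which also repairs a gap in their original construction. We use the fundamental class of $M_i$ instead. It forces the collapsing subgroup to have the largest possible rank, and it yields a map of degree one from $M_i$ to a Seifert fibered model over $X$. In Theorem \ref{thm:sec}, sectional curvature is needed only to see that $Y$ is a manifold.

The main case of Theorem \ref{thm:ric}(b) is $k=3$. Two-dimensional limits are studied, without asphericity, in \cite{BD}. The manifold recognition theorem of Bru\`e, Pigati and Semola \cite{BPS} concerns noncollapsed three-dimensional spaces, and $Y$ is not known to be one. We give a direct argument, which uses their cone rigidity theorem and the simple connectivity of $Y$.

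\section{Preliminary Results}

\subsection{Noncollapsed Limits}

\begin{theorem}[\cite{Gromov}, see {\cite[Section 2.1]{BNS}}]\label{thm:gromov}
If a closed aspherical $n$-manifold satisfies \eqref{ric}, then every unit ball in its universal cover has volume at least $v(n,D)>0$.
\end{theorem}

Let $W$ be a pointed limit of complete $n$-manifolds $W_i$ with ${\rm Ric}\ge-(n-1)$, whose unit balls have volume at least $v$. Let $\vartheta(x,r)$ be $\mathcal H^n(B_r(x))$ divided by the volume of an $r$-ball in hyperbolic $n$-space. It is nonincreasing in $r$, and we write $\vartheta(x)\le1$ for its limit as $r\to0$. For an isometry $g$, set
\[
\|g\|_{x,r}:=r^{-1}\sup_{y\in B_r(x)}\dist(y,gy)\,.
\]
We use the following facts. The first three are due to Cheeger and Colding \cite{CC}.
\begin{itemize}
\item[(L1)] Volume is continuous under convergence. If $r_j\to0$ and $\vartheta(x_j,r_j/R)-\vartheta(x_j,Rr_j)\to0$ for every $R$, then each limit of $(W,r_j^{-1}\dist,x_j)$ is a metric cone with vertex at the base point. Such a cone is $\R^a\times C(\Xi)$, where $C(\Xi)$ contains no line, and its vertices are the points of $\R^a\times\{\text{tip}\}$.
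\item[(L2)] The set $\{\vartheta<1\}$ has Hausdorff dimension at most $n-2$, and its closed subsets disconnect no connected open set. For small $\eta(n)$, the open set $\mathcal R=\{\vartheta>1-\eta(n)\}$ is a manifold. Each compact subset of $\mathcal R$ has a neighborhood which embeds in $W_i$ for large $i$.
\item[(L3)] The isometry group of $W$ is a Lie group.
\item[(L4)] Every neighborhood of a point contains a smaller one whose loops are contractible in the first \cite{PW}.
\item[(L5)] There is $\eps_0(n,v)>0$ such that, for $r\le1$, a group of isometries on which $\|\cdot\|_{x,r}\le\eps_0$ is trivial \cite[Theorem 0.8]{PR}.
\item[(L6)] If $W=\R^{n-3}\times C(\Sigma)$, then $\Sigma$ is an Alexandrov surface homeomorphic to $S^2$ \cite{BPS}.
\item[(L7)] The heat flow $h_t$ commutes with isometries. For $1$-Lipschitz $f$ and $t\le1$, we have $|h_tf-f|\le C\sqrt t$, $|\nabla h_tf|\le C$ and $|\Delta h_tf|\le C/\sqrt t$ \cite{JLZ}. Heat flows pass to limits of such spaces, and bounded functions whose Laplacians tend uniformly to zero subconverge locally uniformly to harmonic functions \cite{AHT,AH,Jiang}.
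\end{itemize}
We also use the Reifenberg theorem \cite[I, Appendix 1]{CC}. If all sufficiently small balls centered near a point of a complete metric space are, after rescaling, $\eps(d)$-close to the unit ball of $\R^d$, then the space is a $d$-manifold near that point.

\begin{theorem}[\cite{Kapovitch}]\label{thm:kap}
In a noncollapsed limit of manifolds with ${\rm Sec}\ge-1$, all iterated spaces of directions are homeomorphic to spheres.
\end{theorem}

\subsection{Dimension and Fixed Sets}

We write $\dim$ for topological dimension. For locally compact separable metric spaces we use four classical facts \cite{Engelking}: the sum theorem for countably many closed sets; the bound of $\dim$ by the Hausdorff dimension; the equality $\dim(Z\times\R)=\dim Z+1$; and the invariance of $\dim$ under quotients by proper actions of discrete groups.

\begin{lemma}\label{lem:fix}
If a nontrivial compact Lie group acts effectively on $W$ by homeomorphisms, then its fixed set has dimension at most $n-1$.
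\end{lemma}

\begin{proof}
By (L2), the manifold points form a connected, dense, invariant open set, whose complement has dimension at most $n-2$. By Newman's theorem \cite[III.9]{Bredon}, the fixed set is nowhere dense in this manifold, so it has dimension at most $n-1$ there. Apply the sum theorem.
\end{proof}

\subsection{Nilpotent Groups}

\begin{theorem}[\cite{KW}]\label{thm:KW}
If $M^n$ is complete with ${\rm Ric}\ge-(n-1)$, then the subgroup of $\pi_1(M,p)$ generated by loops shorter than $\eps(n)$ has a nilpotent subgroup of class at most $n$ and index at most $C(n)$.
\end{theorem}

A finitely generated, torsion-free, virtually nilpotent group of rank $r$ is a Poincar\'e duality group of dimension $r$. Its Fitting subgroup has finite index and is a lattice in a simply connected nilpotent Lie group of dimension $r$. Every closed subgroup of such a Lie group is cocompact in the smallest connected subgroup containing it \cite[Chapter II]{Rag}.

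\begin{theorem}[Seifert construction, {\cite[Chapter 7]{LR}}]\label{thm:seifert}
Let $F$ be a normal subgroup of a discrete group $\Gamma$, and a lattice in a simply connected nilpotent Lie group $N'$. Let $\Gamma/F$ act properly on a connected, locally compact, separable ANR $Y$. Then $\Gamma$ acts on $N'\times Y$, covering the action on $Y$, with $F$ acting by left translations of $N'$.
\end{theorem}

\section{Proof of the main result}\label{sec:main}

We assume only \eqref{ric} until the last paragraph of Step 5, and we pass to subsequences freely. Let $\Gamma_i=\pi_1(M_i)$, which is torsion-free, and take an equivariant limit
\[
(\tM_i,\tilde p_i,\Gamma_i)\to(\tX,\tilde p,G)\,,\qquad X=\tX/G\,.
\]
By Theorem \ref{thm:gromov}, $\tX$ is noncollapsed, and $G$ is a Lie group by (L3). Let $N$ be its identity component, and let $\pi:\tX\to Y:=\tX/N$ be the projection. The discrete group $G/N$ acts properly on $Y$. We call its image in the isometry group $\Lambda$, so that $X=Y/\Lambda$. There are five steps:
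\begin{itemize}
\item[(1)] We map $\Gamma_i$ onto $\Lambda$ with virtually nilpotent kernel.
\item[(2)] A dimension count shows that $N$ is simply connected and acts freely, and determines the rank of the kernel.
\item[(3)] We show that $Y$ is simply connected, and contractible if $\tX$ is a manifold.
\item[(4)] We exclude finite normal subgroups of $\Lambda$.
\item[(5)] We describe the action of $N$ at small scales. Under \eqref{sec}, this shows that $Y$ is a manifold.
\end{itemize}

\subsection{Step 1}

This step follows Fukaya and Yamaguchi \cite{FY}. For $H\le\Gamma_i$, let $H(R)$ be the set of elements moving $\tilde p_i$ by less than $R$. The group $\Gamma_i$ is presented by the generators $\Gamma_i(3D)$ and the relations $\gamma\gamma'=\gamma''$ among them \cite[I.8.10]{BH}. For large $i$, each generator is close to a unique coset of $N$, and this assignment respects the relations. It defines a homomorphism $\psi_i:\Gamma_i\to G/N$.

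If $\gamma_i\to g$, then $\psi_i(\gamma_i)=gN$ for large $i$, since the $\gamma_i$ are words of bounded length. As $G/N$ is finitely generated, $\psi_i$ is eventually onto. Moreover $H_i:=\ker\psi_i$ converges to $N$.

\begin{claim}
For $0<\eps<D$, along a subsequence, $H_i$ is generated by $H_i(\eps)$.
\end{claim}

\begin{proof}
Let $H_i'=\langle H_i(\eps)\rangle$. Since $N$ is connected, for each $R$ we have $H_i(R)\subset H_i'$ when $i$ is large. Hence $H_i'$ is normal in $\Gamma_i$, and $\Gamma_i/H_i'$ is presented by identifying the generators with the same image under $\psi_i$. Only finitely many presentations arise in this way. So we may assume that $\Gamma_i/H_i'\to G/N$ is a fixed epimorphism. A fixed word in its kernel is represented by elements of $H_i(R)$ for a fixed $R$, and is therefore trivial.
\end{proof}

By Theorem \ref{thm:KW}, $H_i$ has a nilpotent subgroup $A_i$ of bounded class and index. By Schreier's lemma, $A_i$ is generated by elements of bounded displacement at $\tilde p_i$. The limit of the $A_i$ has finite index in $N$, so it equals $N$, and $N$ is nilpotent. Its maximal compact subgroup $T$ is thus a central torus, and $N/T$ is simply connected.

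The kernel $K_i$ of $\Gamma_i\to\Lambda$ contains $H_i$ with finite index. Let $r_i$ be its rank. The preimage in $\Gamma_i$ of any finite subgroup of $\Lambda$ is a Poincar\'e duality group of dimension $r_i$.

Finally, choose representatives of the $\Gamma_i$-orbits in $\bar B_D(\tilde p_i)$, map them to $Y$ by a Gromov--Hausdorff approximation followed by $\pi$, and extend equivariantly. This gives equivariant, possibly discontinuous, maps $f_i:\tM_i\to Y$ with $f_i(x_i)\to\pi(x)$ whenever $x_i\to x$. By equivariance,
\begin{equation}\label{f}
\dist(f_i(x),f_i(x'))\le\dist(x,x')+o(1)\quad\text{uniformly for }\dist(x,x')\le1\,.
\end{equation}

\subsection{Step 2}

We first bound $r_i$ from above. For a related estimate on asymptotic cones, see \cite{NPZ}.

\begin{claim}\label{cl:upper}
For large $i$, $r_i\le\dim N/T$.
\end{claim}

\begin{proof}
Iterated commutators of the generators of $A_i$, of length at most $n$, have displacement bounded by some $C$. They generate the quotients of the lower central series. Refining this series, we find normal subgroups $A_i^0\le A_i^1\le\dots\le A_i^{r_i}$ of $A_i$, and elements $a_i^j\in A_i^j$ of displacement at most $C$ which have infinite order modulo $A_i^{j-1}$. Let $A^j\le N$ be the limit of $A_i^j$.

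As a function of $q$, the distance from $(a_i^j)^q\tilde p_i$ to $A_i^{j-1}\tilde p_i$ is unbounded and changes by at most $C$ at each step. So for every $R$ there are $b_i\in A_i^j$ with
\[
\dist(b_i\tilde p_i,\tilde p_i)=\dist(b_i\tilde p_i,A_i^{j-1}\tilde p_i)\in[R,R+C]\,.
\]
Passing to the limit, $A^{j-1}$ is not cocompact in $A^j$. Hence the smallest connected subgroups of $N/T$ containing the images of the $A^j$ increase strictly with $j$.
\end{proof}

We may now assume that $r_i=r$ is constant. The lower bound is a nerve argument, in the spirit of Gromov's vanishing theorem \cite{GromovV}.

\begin{claim}\label{cl:lower}
$n\le\dim X+r$.
\end{claim}

\begin{proof}
Each $x\in X$ has a ball $B_x$ whose preimage in $Y$ is a disjoint union of balls centered at the points over $x$. Take a finite open cover of $X$ of multiplicity at most $\dim X+1$, each member lying in some $B_x$. Cut the preimage of each member into pieces using the corresponding balls. We obtain a locally finite $\Lambda$-invariant cover of $Y$ with positive Lebesgue number. Its nerve $\cN$ has dimension at most $\dim X$. The stabilizer in $\Lambda$ of a simplex is finite and fixes it pointwise.

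By \eqref{f}, for large $i$ the functions $\min\{1,\dist(\cdot,\tM_i\setminus f_i^{-1}(U))\}$, with $U$ in the cover, have no common zero. Normalizing them gives a continuous equivariant map $\tM_i\to\cN$, hence a section of $(\tM_i\times\cN)/\Gamma_i\to M_i$. Fix a prime $p$, and let $\mathbb F$ be $\Z/p$ twisted by the orientation character of $M_i$. Because of the section,
\begin{equation}\label{inj}
\Z/p\cong H^n(M_i;\mathbb F)\longrightarrow H^n_{\Gamma_i}(\cN;\mathbb F)\quad\text{is injective.}
\end{equation}
There is a spectral sequence \cite[VII.7]{Brown}
\begin{equation}\label{ss}
E_1^{a,b}=\prod_\sigma H^b\big((\Gamma_i)_\sigma;\mathbb F\big)\ \Longrightarrow\ H^{a+b}_{\Gamma_i}(\cN;\mathbb F)\,,
\end{equation}
where $\sigma$ runs over the orbits of $a$-simplices. It vanishes for $a>\dim X$ and for $b>r$. The claim follows from \eqref{inj}.
\end{proof}

\begin{claim}\label{cl:T}
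If $T$ is nontrivial, then $\dim(\tX/T)\le n-1$.
\end{claim}

\begin{proof}
Lemma \ref{lem:fix} handles the fixed set. Its complement is a countable union of compact invariant sets $B$, in each of which the orbits have diameter at least some $\delta>0$. These orbits are connected, so each contains at least $\delta/(2\eps)$ points that are $\eps$-separated. An $\eps$-separated subset of $B$ has $O(\eps^{-n})$ points, so one of $B/T$ has $O(\eps^{1-n})$ points. Thus $B/T$ has Hausdorff dimension at most $n-1$, and the sum theorem applies.
\end{proof}

The group $N/T$ is contractible and has no nontrivial compact subgroup. Its proper action on $\tX/T$ is therefore free, and $\tX/T\to Y$ is a trivial principal bundle by the slice theorem \cite{Palais}. Since $\dim X=\dim Y$, we obtain
\[
n\le\dim X+r\le\dim Y+\dim N/T=\dim(\tX/T)\le n\,.
\]
So equality holds throughout, and $T$ is trivial by Claim \ref{cl:T}. With $m:=\dim N$, we have proved that $N$ is simply connected and acts freely, and that
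\[
\tX\cong Y\times\R^m\,,\qquad r=m=n-\dim Y\,.
\]

To see that $m=n-k$, take $x\in\tX$ over a point of $X$ whose tangent cones are all $\R^k$. Let $(W,w,L)$ be an equivariant tangent cone of $(\tX,x,G)$. The lines of $W/L=\R^k$ lift, so $W=\R^k\times Lw$ by the splitting theorem. Every point of $Lw$ is a vertex of $W$, so $W=\R^n$ and $Lw=\R^{n-k}$ by (L1). The orbit $Gx$ is homogeneous, and hence is an $(n-k)$-manifold by the Reifenberg theorem. Near $x$ it coincides with $Nx\cong N$. This proves (i) and (ii), and that $\dim Y=k$.

\subsection{Step 3}

The simple connectivity of $Y$ also follows from \cite{Wang23}; here is a short proof. As a factor of $\tX$, the space $Y$ satisfies (L4), and does so uniformly by cocompactness. Lift a loop in $Y$ to a loop in $\tX$, and approximate it by a loop in $\tM_i$. The latter bounds a disk. Triangulate the disk finely and apply $f_i$ to the vertices. By \eqref{f}, for large $i$ we can fill in the edges and triangles, and this contracts the original loop.

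\medskip

Now assume that $\tX$ is a topological manifold. Then $Y$ is an ANR, and it is uniformly locally contractible. Fix a large $i$ and lift a fine triangulation of $M_i$ to $\tM_i$. Keep the values of $f_i$ on the vertices, and extend skeleton by skeleton over one simplex from each orbit. This gives a continuous equivariant map $f:\tM_i\to Y$.

Apply Theorem \ref{thm:seifert} to $\Gamma_i$ and the Fitting subgroup of $K_i$. We get an action of $\Gamma_i$ on $E:=N'\times Y$, where $N'\cong\R^m$. It is proper and cocompact, and it is free because $\Gamma_i$ is torsion-free. Note that $E\cong\tX$ is a simply connected $n$-manifold.

The pullback of $E\to Y$ by $f$ descends to a bundle over $M_i$ with contractible fiber. A section gives an equivariant map $\alpha:\tM_i\to E$. Since $\tM_i$ is contractible, there is also an equivariant map $\beta:E\to\tM_i$, and $\beta\circ\alpha$ is equivariantly homotopic to the identity. By cocompactness, these maps and this homotopy are proper. Hence $\deg\beta\cdot\deg\alpha=1$.

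A proper map of degree $\pm1$ between oriented $n$-manifolds is surjective on homology, by Poincar\'e duality. So $E$ is acyclic. Thus $Y$ is an acyclic, simply connected ANR, and is contractible. This proves Theorem \ref{thm:ric}(a).

\subsection{Step 4}

We prove (iii), without assuming that $\tX$ is a manifold. Suppose that $\Phi\lhd\Lambda$ is finite and nontrivial, and let $p$ divide $|\Phi|$.

If $\lambda\in\Lambda\setminus\{1\}$ has a fixed point, it has finite order. Lemma \ref{lem:fix}, applied to $\lambda\times{\rm id}$ on $Y\times\R^m$, gives $\dim{\rm Fix}(\lambda)\le k-1$. So the points with nontrivial stabilizer project to a closed set $X_0\subset X$ of dimension at most $k-1$. Cover $X_0$ by small open subsets of $X$ with multiplicity at most $k$. Cover the rest by balls $B_x$ with $x\notin X_0$, and shrink the resulting finite cover to multiplicity at most $k+1$. Use this cover in Claim \ref{cl:lower}. Every $k$-simplex of $\cN$ then has a vertex of the second kind, and hence trivial stabilizer in $\Lambda$.

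The map \eqref{inj} factors through
\begin{equation}\label{fac}
H^n_{\Gamma_i}(\cN/\Phi;\mathbb F)\to H^n_{\Gamma_i}(\cN;\mathbb F)\,.
\end{equation}
As $n=k+m$, both groups are quotients of their terms $E_1^{k,m}$ in \eqref{ss}. On these terms the map is given by restrictions $H^m(\hat\Phi;\mathbb F)\to H^m(K_i;\mathbb F)$, where $\hat\Phi$ is the preimage of $\Phi$ in $\Gamma_i$. By Poincar\'e duality, such a restriction is the transfer on $H_0$, with coefficients in a one-dimensional module. Its source is zero unless $\hat\Phi$ acts trivially on that module, and in that case it is multiplication by $|\Phi|\equiv0$. So \eqref{fac} vanishes, contradicting \eqref{inj}.

\subsection{Step 5}

A \emph{blow-up} is an equivariant limit $(W,w,L)$ of $(\tX,r_j^{-1}\dist,x_j,N)$ with $r_j\to0$. The quotient $W/L$ is the corresponding limit of $Y$. Since $G$ normalizes $N$, we can always keep the $x_j$ in a fixed compact set. Fix a norm on the Lie algebra of $N$.

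The next claim says that small elements of $N$ do not rotate. It is a form of the scaling nonvanishing property introduced in \cite{PR}.

\begin{claim}\label{cl:rot}
If $r_j\to0$, $g_j\in N$ and $\dist(x_j,g_jx_j)=o(r_j)$, then $\|g_j\|_{x_j,r_j}\to0$.
\end{claim}

\begin{proof}
By compactness and (L5), for $\eps>0$ and $\lambda\ge1$ there is $A(\eps,\lambda)$ with the following property. If $\lambda s\le1$ and $\|h\|_{x,s}\ge\eps$, then $\|h^a\|_{x,\lambda s}>\eps_0$ for some $1\le a\le A(\eps,\lambda)$. Set $A=\max\{2,A(\eps_0/2,1)\}$ and $\lambda=A^2$.

Call a scale $s$ good at $x$ if $s\le\delta$ and $\vartheta(x,\delta s)-\vartheta(x,s/\delta)\le\delta$. An isometry of a cone fixing the vertex commutes with dilations. So by (L1) we can fix $\delta>0$ such that, at good scales,
\[
\dist(x,hx)\le\delta s\ \text{ and }\ \|h\|_{x,s}>\eps_0\quad\Longrightarrow\quad\|h\|_{x,\lambda s}\ge\eps_0/2\,.
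\]

Suppose that $\|g_j\|_{x_j,r_j}\ge\eps>0$, and drop the index $j$. Let $q(s)$ be the least positive integer $q$ with $\|g^q\|_{x,s}>\eps_0$. Then $q(r)\le A(\eps,1)$, and $q(\lambda s)\le A(\eps_0,\lambda)\,q(s)$ whenever $\lambda s\le1$. If moreover $s$ is good and $q(s)\dist(x,gx)\le\delta s$, then $q(\lambda s)\le A\,q(s)$.

By monotonicity of $\vartheta$, only boundedly many of the scales $s_l=\lambda^lr\le1$ are not good. Induction on $l$ therefore gives $q(s_l)\le CA^l$, with $C$ independent of $j$. The condition needed in the induction holds because $CA^l\dist(x,gx)\le\delta\lambda^lr$ for large $j$. At the last scale $s_*\in(1/\lambda,1]$ we find
\[
q(s_*)\le Cr^{-1/2}\,.
\]

Write $g=\exp\xi$. The action is free and proper, so $\exp\xi'$ moves $x$ by at least some $c>0$ whenever $|\xi'|\ge1$. Applying this to a power of $g$ gives $|\xi|\le Cr$. By continuity of the action, $\|\exp\xi'\|_{x,s_*}\le\eps_0$ when $|\xi'|\le c'$. Hence $q(s_*)\ge c'/(Cr)$, which is a contradiction for small $r$.
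\end{proof}

By a diagonal argument, every blow-up satisfies, for each $C$,
\begin{equation}\label{down}
\sup\{\|g\|_{w,R}:g\in L,\ \dist(w,gw)\le C\}\to0\quad\text{as }R\to\infty\,.
\end{equation}
By (L5), $L$ has no nontrivial compact subgroup.

\begin{claim}\label{cl:path}
There is $C$ such that, if $\dist(x,\exp(\xi)x)\le r\le1/C$, then $\dist(x,\exp(t\xi)x)\le Cr$ for all $t\in[0,1]$.
\end{claim}

\begin{proof}
Otherwise there are counterexamples with $\xi_j\to0$, for which $\varrho_j:=\max_t\dist(x_j,\exp(t\xi_j)x_j)$ tends to zero and $r_j=o(\varrho_j)$. Blow up at scale $\varrho_j$. By Claim \ref{cl:rot}, $\exp\xi_j$ converges to the identity. The arcs $\exp([0,1]\xi_j)$ then converge to a compact set which is closed under multiplication. This is a nontrivial compact subgroup of $L$.
\end{proof}

Call a sequence $(x_j,r_j)$ with $r_j\to0$ \emph{pinched} if $\vartheta(x_j)-\vartheta(x_j,Rr_j)\to0$ for every $R$. Then $(x_j,s_j)$ is also pinched whenever $s_j\le r_j$.

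\begin{proposition}\label{prop:blow}
Along a pinched sequence, $W=\R^m\times Z$ for a metric cone $Z$, and $L=\R^m$ acts by translations. In particular, $Z$ is the limit of the rescalings of $Y$.
\end{proposition}

\begin{proof}
By (L1), $W=\R^a\times C(\Xi)$. Every isometry is the product of a Euclidean motion and an isometry of $C(\Xi)$ fixing the tip. By \eqref{down}, $L$ is a closed group of translations of $\R^a$. By Claim \ref{cl:path}, its elements have square roots in $L$, so $L$ is a linear subspace.

The same reasoning applies at all scales $s_j\le r_j$. So for large $j$ the homogeneous space $Nx_j$ is, at every scale below $r_j$, as close as we wish to a Euclidean space. By continuity in the scale, that space always has dimension $\dim L$. The Reifenberg theorem gives $\dim L=\dim Nx_j=m$.
\end{proof}

Finally, assume \eqref{sec}. Then $Y$ is an Alexandrov space, and we argue as in \cite[Section 2.4]{BNS}. A constant sequence of base points is pinched, so $T_x\tX=\R^m\times T_{\pi(x)}Y$. Hence each space of directions of $Y$ is an iterated space of directions of $\tX$, and is a sphere by Theorem \ref{thm:kap}. By Perelman's conical neighborhood theorem \cite{Perelman}, $Y$ is a topological manifold. So is $\tX\cong Y\times\R^m$, and $Y$ is contractible by Step 3. This completes the proof of Theorem \ref{thm:sec}. \qed

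\section{Limits of dimension at most three}

Only part (b) of Theorem \ref{thm:ric} remains. By part (a), it suffices to show that $Y$ is a manifold. If $k\le2$, multiply the $M_i$ by a fixed flat $T^{3-k}$. This replaces $Y$ by $Y\times\R^{3-k}$, and a factor of dimension at most two of a manifold is a manifold \cite[V.16]{Sheaf}. So we assume $k=3$.

Let $S\subset Y$ be the closed set of non-manifold points, and suppose that $S\neq\emptyset$. Set $\rho=\dist(\cdot,S)$. We will localize near points of $S$ of almost maximal density, show that $S$ is totally disconnected there, and then show that these points are manifold points after all.

Functions on $Y$ are identified with $N$-invariant functions on $\tX$. The density $\vartheta$, the Laplacian and the heat flow are always those of $\tX$.

\subsection{Localization}

Let $\Theta=\sup_S\vartheta$. Choose $y_j\in S$, $R_j\to0$ and $0<\eps_j\le R_j/j$ such that
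\[
\vartheta(\cdot,R_j)>\Theta-1/j\quad\text{on }B_{j\eps_j}(y_j)\,,
\]
and set $\Omega_j=B_{\eps_j}(y_j)$. If $\Theta=1$, then by Proposition \ref{prop:blow} all limits at points of $\Omega_j$ and scales below $\eps_j$ are $\R^3$. The Reifenberg theorem would give $y_j\notin S$ for large $j$. Hence $\Theta<1$, and by (L2)
\begin{equation}\label{conn}
O\setminus S\text{ is connected and dense in }O\text{, for every connected open }O\subset Y.
\end{equation}

Call $(s_j,r_j)$ \emph{admissible} if $s_j\in S\cap\Omega_j$ and $r_j\le\eps_j$. Let $(Z,z,S_\infty)$ be a limit of $(Y,r_j^{-1}\dist,s_j,S)$ along such a sequence. All points of $S$ within distance $O(r_j)$ of $s_j$ are pinched at scale $r_j$. So every point of $S_\infty$ is a vertex of $Z$, of density $\Theta$. By (L1) and (L6), one of the following holds:
\begin{itemize}
\item[(I)] $S_\infty=\{z\}$, and $Z$ is a cone over a topological $2$-sphere;
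\item[(II)] $Z=P:=\R\times C(S^1_{2\pi\Theta})$, and $S_\infty$ is contained in the axis $\ell=\R\times\{\text{tip}\}$.
\end{itemize}
Here $S^1_{2\pi\Theta}$ is the circle of length $2\pi\Theta$.

\subsection{Two Lemmas}

\begin{lemma}\label{lem:loops}
The manifold $Y\setminus S$ is orientable. There is $C$ such that, if $r\le1/C$ and $B_{Cr}(y)\cap S=\emptyset$, then every loop in $B_r(y)$ is contractible in $B_{Cr}(y)$.
\end{lemma}

\begin{proof}
By (L2), a loop in $(Y\setminus S)\times\R^m\subset\tX$ can be moved into $\mathcal R$. There it has a neighborhood which embeds in the orientable manifold $\tM_i$. This proves orientability.

Next, $\pi_1(B)$ is torsion-free for every connected open $B\subset Y\setminus S$. Otherwise some compact submanifold of $B$ has torsion in its fundamental group. By the prime decomposition and the sphere theorem \cite{Hempel}, $B$ then contains a compact submanifold which is bounded by one tame sphere and is not simply connected. By van Kampen's theorem, this contradicts $\pi_1(Y)=1$.

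The image of $\pi_1(B_r(y))$ is generated by loops of length at most $3r$ based at $y$. So it suffices to show that these have finite order in $\pi_1(B_{Cr}(y))$. Lift such a loop to a path of the same length in $\tX$, and close it up inside an orbit using Claim \ref{cl:path}. We get a loop in some ball $B_{C'r}(x)$, which we approximate by loops $c_i$ in $B_{2C'r}(x_i)\subset\tM_i$.

We now use Anderson's volume argument \cite{Anderson}. For $R\le1$ and large $q=q(n,D)$, the subgroup of $\pi_1(B_R(x_i))$ generated by loops shorter than $R/(4q)$ has fewer than $q$ elements. Indeed, otherwise the universal cover of $B_R(x_i)$ has a ball of radius $R/2$ containing $q$ disjoint fundamental domains for $B_{R/4}(x_i)$. This contradicts Bishop's inequality and Theorem \ref{thm:gromov}.

Taking $R$ to be a large fixed multiple of $r$, the loop $c_i^{q!}$ bounds a disk in $B_R(x_i)$. If $B_{2R}(y)$ misses $S$, it is a manifold. For large $i$ the disk can then be transferred to it by $f_i$, as in Step 3.
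\end{proof}

Triangulating finely and filling in triangles by Lemma \ref{lem:loops}, we obtain the following \emph{transfer principle}. Along an admissible sequence, suppose that two sequences of loops converge uniformly to loops which are homotopic in $B_R(z)\setminus S_\infty$. Then for large $j$ they are homotopic in $B_{(R+1)r_j}(s_j)\setminus S$. The same holds for paths with common endpoints.

\medskip

For the second lemma, let $Z$ be $\R^3$ or $P$. Let $\pr:Z\to\R^a$ be the projection to the maximal Euclidean factor, so that $a=3$ or $a=1$. Let $(x_j,r_j)$ be a pinched sequence in $Y$ with limit $Z$. We say that maps $F_j:Y\to\R^a$ are \emph{coordinates at} $(x_j,r_j)$ if there are invertible affine maps $A_j$ such that, locally uniformly at scale $r_j$ and up to subsequences,
\[
r_j^{-1}A_jF_j\to\pr\,,\qquad r_j\,\Delta(A_jF_j)\to0\,.
\]

Coordinates exist after a slight change of scale. Each component of $\pr$ is the limit of rescaled $1$-Lipschitz functions $\tau_j$, namely normalized distances from far away points. By (L7), the functions $r_j^{-1}h_{r_j^2}\tau_j$ have the same limit, and $r_j\Delta h_{r_j^2}\tau_j$ is bounded. Now replace $r_j$ by $\kappa_jr_j$, with $\kappa_j\to0$ slowly enough.

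The lemma is a version of the transformation theorem of \cite{CJN}.

\begin{lemma}\label{lem:coord}
Let $F_j$ be coordinates at $(x_j,t_j)$, and assume that the limit is the same $Z$ along all scales $r_j\le t_j$. Then $F_j$ are coordinates at $(x_j,r_j)$ whenever $r_j=O(t_j)$.
\end{lemma}

\begin{proof}
By separation of variables, the homogeneous harmonic functions on $Z$ are affine functions of $\pr$, or have degree at least $1+\mu:=\min\{2,1/\Theta\}>1$. So a harmonic map $\phi:B_1(z)\to\R^a$ with $|\phi|\le\eps$ satisfies
\[
|\phi-B\circ\pr|\le C\eps\lambda^{1+\mu}\quad\text{on }B_\lambda(z)\,,\ \lambda\le1/2\,,
\]
for an affine map $B$ with coefficients at most $C\eps$. Fix $\lambda\le1/4$ with $C\lambda^\mu\le1/4$, and fix a small $\eps$.

Choose $\delta_j\to0$ so that all scales below $t_j$ are $\delta_j$-close to $Z$, and so that $\delta_j$ bounds the normalized Laplacian at scale $t_j$. Call $r\le t_j$ controlled if, for some invertible affine $A$ and some $\delta_j$-approximation,
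\[
|r^{-1}AF_j-\pr|\le\eps\,,\qquad r|\Delta(AF_j)|\le\delta_j\quad\text{on }B_r(x_j)\,.
\]
For large $j$, the scale $t_j$ is controlled.

We claim that, for large $j$, if $r$ is controlled then so is $\lambda r$. Along a sequence of counterexamples, $r^{-1}AF_j$ converges to an $L$-invariant harmonic map on the unit ball of $\R^m\times Z$, by (L7) and Proposition \ref{prop:blow}. Write it as $\pr+\phi$. Composing with $({\rm id}+B)^{-1}$ makes the error on $B_\lambda(z)$ at most $\eps\lambda/2$. At the new scale, the bound on the normalized Laplacian is multiplied by at most $\lambda(1+C\eps)\le1$. This is a contradiction.

Thus all the scales $\lambda^lt_j$ are controlled. Since $\eps$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The Singular Set Contains No Continuum}

\begin{claim}\label{cl:arc}
For large $j$, the set $S\cap\Omega_j$ is totally disconnected.
\end{claim}

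\begin{proof}
Suppose not. Being locally compact, $S\cap\Omega_j$ then contains a nondegenerate continuum $Q_j$, for infinitely many $j$. At points of $Q_j$ and scales $o(\diam Q_j)$, we have $S_\infty\ne\{z\}$, so the limit is $P$. Choose $s_j\in Q_j$, scales $t_j=o(\diam Q_j)$, and real valued coordinates $u_j$ at $(s_j,t_j)$. By Lemma \ref{lem:coord}, they are coordinates at all points of $Q_j\cap B_{t_j}(s_j)$ and all scales $O(t_j)$.

\emph{Reduction to an arc.} For large $j$, we have $u_j(s')\ne u_j(s'')$ for all distinct $s'\in Q_j\cap B_{t_j}(s_j)$ and $s''\in S\cap B_{t_j}(s_j)$. To see this, blow up at $s'$ at scale $\dist(s',s'')$, and note that $s''$ converges to another point of $\ell$. So $u_j$ maps a nondegenerate subcontinuum $Q_j'\subset Q_j\cap B_{t_j/2}(s_j)$ homeomorphically onto an interval. Moreover, $S$ coincides with the arc $Q_j'$ near any of its interior points.

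Fix such a point $o_j$. Choose $\sigma_j\le t_j$ so that $B_{j\sigma_j}(o_j)$ contains neither an endpoint of $Q_j'$ nor a point of $S\setminus Q_j'$. At points of $S\cap B_{2\sigma_j}(o_j)$ and scales below $\sigma_j$, we then have $S_\infty=\ell$. Indeed, the two halves of the arc converge to opposite half-axes, because $u_j$ is monotone along it.

\emph{A regularized distance.} By (L7), fix $\kappa\in(0,1)$ with $|h_{(\kappa s)^2}\rho-\rho|\le s/2$ for $s\le1$. Take a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and set
\[
b:=\int_0^1\chi\big(s^{-1}h_{(\kappa s)^2}\rho\big)\,ds\,.
\]
The integrand is $1$ for $s\le2\rho/5$ and $0$ for $s\ge2\rho$. Hence, where $0<\rho<1/2$,
\[
2\rho/5\le b\le2\rho\,,\qquad|\Delta b|\le C/\rho\,.
\]
In a blow-up with $S_\infty=\ell$, the rescaled $b$ converges to the analogous integral over $(0,\infty)$. This limit is $1$-homogeneous and invariant under the isometries of $P$. So it is a positive multiple of $\dist(\cdot,\ell)$.

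\emph{A submersion.} We show that, for large $j$, the map $(u_j,b)$ is a topological submersion on $B_{\sigma_j}(o_j)\setminus S$. Let $x_j$ be any sequence in these sets, and blow up at a nearest point of $S$ at scale $\rho(x_j)$. Then $x_j$ converges to a flat point of $P$. Near that point, the normalized $u_j$ and $b$ have bounded Laplacians, and their limits have independent differentials.

Pass to a scale $r_j$ with $r_j/\rho(x_j)\to0$ slowly, and add a third function $w_j$ by the construction above. We obtain coordinates $(u_j,b,w_j)$ at $(x_j,r_j)$, with $Z=\R^3$. Since $\vartheta(\cdot,r_j)\to1$ on $B_{r_j}(x_j)$, Lemma \ref{lem:coord} applies at all points of this ball. Blowing up at the distance between two points with equal images, we see that $(u_j,b,w_j)$ is injective on the ball for large $j$. By invariance of domain it is a chart near $x_j$, as required.

\emph{Conclusion.} Fix a large $j$, drop the index, and normalize $u(o)=0$. In $\bar B_\sigma(o)$, the map $(u,b)$ vanishes only at $o$. So for small $\eps$ it restricts to a proper map
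\[
V:=\{y\in B_\sigma(o):|u|<\eps,\ b<\eps\}\longrightarrow(-\eps,\eps)\times[0,\eps)\,,
\]
which sends the arc $V\cap S$ homeomorphically onto $(-\eps,\eps)\times\{0\}$. On $V\setminus S$ it is a proper topological submersion, hence a fiber bundle \cite{Sieb}. The bundle is trivial, and its fiber is a closed $1$-manifold.

By properness, each component of $V\setminus S$ accumulates on the arc, so $V$ is connected. By \eqref{conn}, the fiber is a single circle. Let $\omega:V\setminus S\to S^1\subset\mathbb C$ be the fiber coordinate of a trivialization. Then $(u,b\,\omega)$ extends to a continuous proper bijection from $V$ onto $(-\eps,\eps)\times\{|\zeta|<\eps\}$. This is a homeomorphism, contradicting $o\in S$.
\end{proof}

\subsection{Loops in the Complement}

\begin{claim}\label{cl:lcc}
There is $C_1$ such that, for large $j$, for $s_0\in S$ near $y_j$ and for small $r_0$, every loop in $B_{r_0}(s_0)\setminus S$ is contractible in $B_{C_1r_0}(s_0)\setminus S$.
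\end{claim}

\begin{proof}
In the models, \emph{moving outward} means moving radially away from $z$ in case (I), and away from $\ell$ in case (II). This never decreases the distance to $S_\infty$, and after time $t$ that distance is at least $t$. All the statements below concern points near $y_j$ and small scales, with $j$ large. They are proved by contradiction along admissible sequences.

\emph{Pushing loops away from $S$.} We have the following two facts.
\begin{itemize}
\item[(A)] A point with $r/2\le\rho\le4r$ can be joined to $\{\rho\ge4r\}$ by a path of length at most $6r$ in $\{\rho\ge r/3\}$.
\item[(B)] A path of length at most $13r$ in $\{\rho\ge r/3\}$, with endpoints in $\{\rho\ge4r\}$, is homotopic relative to its endpoints to a path in $\{\rho\ge3r\}$. The homotopy avoids $S$ and stays within distance $Cr$ of the path.
\end{itemize}
For (A), move outward for time $5$ in the model, and approximate by a broken geodesic. For (B), we may assume that the path meets $\{\rho<3r\}$, and we blow up at a nearest point of $S$. Perturb the limit path off $\ell$ in case (II), and move it outward for time $4$. The new path and the tracks of its endpoints stay at distance greater than $3$ from $S_\infty$. Now apply the transfer principle.

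Given a loop in $\{\rho\ge r\}$, make it rectifiable by a small homotopy, and cut it into arcs of length at most $r$. Insert the paths from (A), and their inverses, at the division points with $\rho<4r$. Then apply (B). This deforms the loop into $\{\rho\ge3r\}$ within distance $Cr$. Iterating, we find a constant $C_0\ge4$ such that every loop in $B_{r_0}(s_0)\setminus S$ is homotopic in $B_{C_0r_0}(s_0)\setminus S$ to a loop in $\{\rho\ge r_0\}$.

\emph{Essential scales.} Let $O=B_{10C_0r_0}(s_0)$. For $s\in S\cap B_{3r_0}(s_0)$ and $r\le r_0$, call $(s,r)$ \emph{essential} if $B_{C_0r}(s)\cap\{\rho\ge r\}$ contains a loop which is not contractible in $O\setminus S$. It suffices to show that $(s_0,r_0)$ is not essential.

If $(s,r)$ is essential, there is a noncontractible loop of length at most $Cr$ in the slightly larger set $B_{(C_0+1/2)r}(s)\cap\{\rho\ge r/2\}$. Indeed, by Lemma \ref{lem:loops} the original loop can be deformed into a geodesic graph on a net of mesh $cr$. This graph has boundedly many vertices, so its fundamental groups are generated by loops with boundedly many edges.

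Along an admissible sequence of essential pairs, these loops subconverge. By the transfer principle, the limit loop is not contractible in $B_{C_0+1}(z)\setminus S_\infty$. This excludes case (I). In case (II), the limit loop is homotopic to a power of any meridian around $\ell$ in that ball. So $S_\infty$ contains $\ell\cap B_{C_0+1}(z)$, and the approximations of the meridians of radius one are not contractible in $O\setminus S$. Consequently, for large $j$, if $(s,r)$ is essential then:
\begin{itemize}
\item $S\cap B_r(s)$ contains a point other than $s$;
\item for each $s'\in S\cap B_r(s)$, some $s''\in S$ is at distance less than $2r/3$ from both $s$ and $s'$;
\item $(s',2r/3)$ is essential for each $s'\in S\cap B_r(s)\cap B_{3r_0}(s_0)$.
\end{itemize}

Suppose that $(s_0,r_0)$ is essential, and take $s_1\ne s_0$ in $S\cap B_{r_0}(s_0)$. Repeatedly inserting the points $s''$ gives a map from the dyadic rationals of $[0,1]$ to $S\cap B_{3r_0}(s_0)$. Consecutive points of generation $l$ are at distance less than $(2/3)^lr_0$. So the map extends to a path in $S$ from $s_0$ to $s_1$, contradicting Claim \ref{cl:arc}.
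\end{proof}

\subsection{End of the proof of Theorem \ref{thm:ric}}

The remaining argument is classical three-dimensional topology; compare \cite{BL}. Fix a large $j$ and triangulate $Y\setminus S$. By Claim \ref{cl:arc}, $S$ is zero-dimensional near $y_j$. So $y_j$ has a small compact connected neighborhood $V$ whose frontier is a PL surface missing $S$.

Let $O\subset{\rm int}\,V$ be an open neighborhood of $S\cap V$ whose components have diameter less than a given $\eps$. By \eqref{conn}, there is a compact connected set $V_0\subset V\setminus S$ containing $V\setminus O$. By Claim \ref{cl:lcc}, $S\cap V$ has a compact neighborhood in $V\setminus V_0$, with PL frontier $F$ missing $S$, such that every loop in $F$ is contractible in $V\setminus(V_0\cup S)$.

Compress $F$ in this orientable $3$-manifold, using the loop theorem \cite{Hempel}, until it is incompressible. All its loops remain contractible, so the result is a disjoint union of spheres. Compression does not change the mod $2$ intersection number with a path from $V_0$ to $S\cap V$. Since $Y$ is simply connected, each sphere separates $Y$. One side contains the connected set $V_0\cup(Y\setminus V)$, and the other side lies in a component of $O$. Take the maximal ones among the latter sides that meet $S$. They are finitely many disjoint compact sets of diameter less than $\eps$, each bounded by one PL sphere, and their interiors cover $S\cap V$.

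Repeat this with $\eps\to0$, each generation lying in the interior of the previous one. Removing from a member the interiors of the next generation leaves a compact $3$-manifold bounded by spheres. It is simply connected by van Kampen's theorem. By the Poincar\'e conjecture \cite{MT}, it is a ball with finitely many holes.

Map these pieces successively onto round balls with round holes, matching along the spheres, with radii tending to zero. The maps extend continuously over $S$, and give a homeomorphism from each member of the first generation onto a closed $3$-ball. Thus $y_j$ is a manifold point, a contradiction. Hence $S=\emptyset$. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:tori}]
By (ii), $\Lambda$ is finitely generated and nilpotent of rank $k$, and it is abelian in the case of tori. Its torsion subgroup is finite and normal, hence trivial by (iii). So $\Lambda$ acts freely, $Y$ is the universal cover of $X$, and $\pi_1(X)\cong\Lambda$.

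If $k\le3$, then $X$ is a manifold by Theorem \ref{thm:ric}(b). Whenever $X$ is a manifold, so is $\tX$, and $X$ is aspherical by Theorem \ref{thm:ric}(a). A closed aspherical manifold with nilpotent fundamental group is homeomorphic to the corresponding nilmanifold. This is \cite{FH} for $k\ge5$ and \cite[11.5]{FQ} for $k=4$. For $k=3$ it follows from \cite{MT} and Waldhausen's theorem \cite[Chapter 13]{Hempel}, and for $k\le2$ it is classical.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rong}]
By (ii) and the type $\mathcal A_s$ condition, each finite subgroup of $\Lambda$ has finitely many conjugates. By Dietzmann's lemma, these generate a finite normal subgroup, which is trivial by (iii). So $\Lambda$ acts freely on the contractible manifold $Y$.
\end{proof}

\end{document}
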